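\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\Ban}{\operatorname{Ban}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Morita equivalence for quantum Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Morita equivalence of quantum tori to the quantized algebra of geodesic functions on the Teichm\"uller space of a closed surface, that is, to the Kauffman bracket skein algebra at $q=e^{\pi i\tau}$ with $\tau$ real and irrational. In every genus $g\ge2$, the category of bounded representations of the skein algebra at $\tau$ is equivalent to that of its even part at $-1/\tau$, and the norm closures of the two algebras in corresponding representations are Morita equivalent. This is an analytic Langlands duality between the quantum character varieties of $SL_2$ and $PGL_2$. For the subalgebra attached to a Lagrangian subgroup of the mod $2$ homology, the category is invariant under the whole modular group. The equivalence is given by an explicit bimodule built from the quantum dilogarithm.
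\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quantum torus, generated by two invertible elements with $XY=q^2YX$, $q=e^{\pi i\tau}$, has a symmetry that formal deformation theory does not see. For real irrational $\tau$, Rieffel \cite{R1} proved that its $C^*$-completion is Morita equivalent to the one with parameter $\gamma\tau$, for every $\gamma\in PSL_2(\Z)$. The equivalence is given by the Heisenberg modules of Connes \cite{Co}. The pair $\tau=b^2$, $1/\tau=b^{-2}$ appears again in Faddeev's modular double \cite{Fa} and in the quantization of Teichm\"uller spaces by Kashaev \cite{Kas} and by Chekhov and Fock \cite{CF}. In higher rank it is accompanied by the passage to the Langlands dual group \cite{FG}, \cite{GS}. These constructions produce two commuting algebras of operators on one space. Commutation alone, however, does not turn representations of one algebra into representations of the other.

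Frenkel and Kim \cite{FK} derived the quantum Teichm\"uller space from the modular double of the quantum plane. They conjectured that the Morita equivalence between $\tau$ and $\gamma\tau$ persists for the quantum plane in a suitable sense, and that it plays a role in the quantization of Teichm\"uller space. There are related expectations elsewhere. Soibelman \cite[\S6.3]{So} asked whether the Morita equivalence of quantum tori extends to other quantized function algebras. Kapustin \cite{Kap} argued from gauge theory that the quantized moduli spaces of flat connections for Langlands dual groups are derived Morita equivalent. The usual forms of quantum Langlands duality concern other categories. The de Rham form, whose proof at irrational level is announced in \cite{O}, compares twisted $D$-modules on moduli stacks of bundles. The Betti form \cite{BN}, \cite{Bo} has a quantum character stack on one side only. For skein modules of closed $3$-manifolds there is a conjectural equality of dimensions \cite{J}. In this paper we prove a Morita equivalence between two quantum character varieties, for every closed surface of genus at least two.

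Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $\cS_\tau$ be its Kauffman bracket skein algebra over $\C$ at
\[
A=e^{\pi i\tau/2},\qquad q=A^2,\qquad \tau\in\R\setminus\Q .
\]
It quantizes the algebra of geodesic functions on the Teichm\"uller space, which is the coordinate ring of the $SL_2$ character variety. It is graded by $H_1(\Sigma;\Z/2)$. For a subgroup $H\subset H_1(\Sigma;\Z/2)$, let $\cS^H_\tau$ be the subalgebra spanned by the links with class in $H$, and let $H^\perp$ be the orthogonal subgroup for the intersection form. The even part $\cS^0_\tau$ quantizes the component of the $PGL_2$ character variety that contains the Teichm\"uller space. For an algebra $\mathcal B$, let $\Ban(\mathcal B)$ be the category of its representations by bounded operators on Banach spaces, with bounded intertwiners as morphisms. Our main result (Theorem \ref{thm:main}) is an equivalence
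\begin{equation}\label{eq:S}
\Ban(\cS^H_\tau)\simeq\Ban\big(\cS^{H^\perp}_{-1/\tau}\big)
\end{equation}
for every $H$ and every real irrational $\tau$, with no Diophantine condition. It takes Hilbert spaces to Hilbert spaces. The norm closures of the two algebras in corresponding representations are Morita equivalent as rings, just as in Rieffel's theorem. For $H=H_1(\Sigma;\Z/2)$ the equivalence exchanges $SL_2$ and $PGL_2$. For $H=H^\perp$ we deduce (Theorem \ref{thm:modular}) that
\begin{equation}\label{eq:mod}
\Ban(\cS^H_\tau)\simeq\Ban(\cS^H_{\gamma\tau})\qquad\text{for all }\gamma\in PSL_2(\Z).
\end{equation}
Thus the modular invariance expected in \cite{FK} holds for the algebra of observables of the quantum Teichm\"uller space itself. We do not treat the other half of that conjecture, which concerns an infinite tensor product of bimodules.

We start from the action of the skein algebra by difference operators in Fenchel--Nielsen coordinates \cite{DS}. In Liouville theory these are the Verlinde loop operators \cite{AGGTV}, \cite{DGOT}, and the operators for $b$ and $b^{-1}$ are known to commute up to signs; see also \cite{Bu}. We characterize the skein algebra among difference operators by conditions on poles and residues. The model for this step is the description of Hecke algebras in \cite{GKV}. The use of several trivializations at once follows Teleman's description of Coulomb branches \cite{Te}, whose relation to skein algebras is studied in \cite{AS}.

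The bimodule consists of functions that decay very fast along the direction of the shifts, which is perpendicular to the usual spectrum of the geodesic lengths. Its two pairings are analogues of Rieffel's inner products \cite{R2}. Unlike the case of a torus, the poles of a pairing can be dense in real hypersurfaces, and the main step is to show that it is nevertheless a limit of skeins. We then write the identity as an integral of pairings. This uses the irrationality of $b^2$ and the fact that the zeros of the quantum dilogarithm fill only one quadrant of the lattice of periods.

\section{Quantum dilogarithm}

\subsection{The function and its zeros}

In Sections 2--5 we fix $b>0$ with $b^2\notin\Q$. A tilde marks the object obtained by replacing $b$ with $b^{-1}$, and every statement has a dual version obtained in this way. Put $S(z)=G(iz)$, where $G$ is the quantum dilogarithm of \cite[\S2.1]{FK}. We use only the following standard facts (see \cite{Ru}):
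\begin{equation}\label{eq:dilog}
\frac{S(z+b^{\pm1}/2)}{S(z-b^{\pm1}/2)}=2\cos\pi b^{\pm1}z,\qquad S(z)=\frac{E(z)}{E(-z)} .
\end{equation}
Here $E(z)=1/\Gamma_2(\frac{b+b^{-1}}2-z\,|\,b,b^{-1})$ is the reciprocal of a Barnes double gamma function. It is entire of finite order, and its zeros are the points
\begin{equation}\label{eq:zeros}
mb^{-1}+nb,\qquad m,n\in\{\tfrac12,\tfrac32,\tfrac52,\dots\}.
\end{equation}
Both $S$ and $E$ are unchanged under $b\mapsto b^{-1}$. By \eqref{eq:dilog}, $S(z)S(-z)=1$, and $S^{\pm1}$ grows at most exponentially when $\Im z$ stays in a compact subset of $\R\setminus\{0\}$.

\subsection{Polarizations and shift operators}

Divide a disc into $g$ faces by $g-1$ parallel chords. The boundary circle and the chords form a planar trivalent graph $\Gamma$ without loops or bridges. Let $I$ be its set of $3g-3$ edges. We regard a face as a set of edges, and we do not count the exterior as a face. The space $\C^I$ has coordinates $x_e$ and unit vectors $\delta_e$. The group $W=\{\pm1\}^I$ acts on it, and $s_e\in W$ changes the sign of $x_e$.

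The \emph{weights} of a vertex with edges $i,j,k$ are the eight linear forms
\[
\ell(x)=\tfrac12(\pm x_i\pm x_j\pm x_k).
\]
Weights of different vertices are regarded as distinct. Let $\Lambda\subset\Z^I$ be the lattice on which all weights are integral, and put $\Lambda_+=\Lambda\cap\Z_{\ge0}^I$ and $|\lambda|=\sum_e|\lambda_e|$. A \emph{polarization} $\Pi$ is a set of weights that contains one member of each pair $\pm\ell$.

\begin{definition}
A section is a family $\psi=(\psi_\Pi)$ of meromorphic functions, indexed by the polarizations, such that
\[
\psi_{\Pi'}(x)=\psi_\Pi(x)\prod_{\ell\in\Pi'\setminus\Pi}S(\ell(x)).
\]
A dual section is defined in the same way with $1/S$ in place of $S$. We call $\psi_\Pi$ the form of $\psi$ in the gauge $\Pi$.
\end{definition}

The product of a section and a dual section is a function. The group $W$ acts on both by $(w\psi)_{w\Pi}(wx)=\psi_\Pi(x)$. Write $T^y\psi(x)=\psi(x+y)$. For $\lambda\in\Lambda$, let $r_\lambda$ be the operator given in the gauge $\Pi$ by
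\begin{equation}\label{eq:r}
r_\lambda=\prod_{\ell\in\Pi,\ \ell(\lambda)<0}\ \prod_{j=1}^{-\ell(\lambda)}2\cos\pi b\big(\ell(x)-(j-\tfrac12)b\big)\cdot T^{b\lambda}.
\end{equation}
The inner product equals $S(\ell(x))/S(\ell(x+b\lambda))$, so \eqref{eq:r} is a well-defined operator on sections. We have $wr_\lambda w^{-1}=r_{w\lambda}$. Also $r_\lambda r_\mu=r_{\lambda+\mu}$ if $\ell(\lambda)\ell(\mu)\ge0$ for all weights, because both operators are then pure shifts in one gauge.

A \emph{difference operator} is a finite sum $F=\sum_{\lambda\in\Lambda}F_\lambda r_\lambda$ with meromorphic coefficients. In the gauge $\Pi$ we write it as $\sum F_\lambda^\Pi T^{b\lambda}$. Note that $F_\lambda=F^\Pi_\lambda$ if all $\ell\in\Pi$ are nonnegative on $\lambda$. Difference operators act on dual sections from the right, by $(\varphi F)_\Pi=\sum T^{-b\lambda}(F^\Pi_\lambda\varphi_\Pi)$.

\section{Modular double of the skein algebra}

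\subsection{The skein algebra as difference operators}

Write $\cS=\cS_{b^2}$. It has a basis of multicurves, and it is Noetherian \cite[Theorem 3]{PS}. Identify $\Sigma$ with the boundary of a regular neighborhood of $\Gamma$ in $\R^3$. Let $\alpha_e$ be the meridian of the edge $e$, and let $\beta_f$ be the planar curve that runs around the face $f$. These curves are nonseparating, any two meet at most once, and they include the Lickorish generators of the mapping class group. By \cite[Theorem 1.1]{Sa}, such a family generates $\cS$ whenever $A^4\ne1$.

Multicurves are classified by their Dehn--Thurston coordinates $(\lambda,t)\in\Lambda_+\times\Z^I$. Here $\lambda_e$ is the intersection number with $\alpha_e$, and $t_e$ is the twist. If $\lambda_e=0$, then $t_e\ge0$ is the number of components parallel to $\alpha_e$. Put
\[
X_e=e^{\pi ibx_e},\qquad \Delta_\lambda(x)=\prod_e\prod_{j=0}^{\lambda_e-1}2\sin\pi b(x_e+jb)\quad(\lambda\in\Lambda_+).
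\]
We call $\mu\in\Lambda$ a \emph{step of the face $f$} if $\mu_e=\pm1$ for $e\in f$ and $\mu_e=0$ otherwise. The following is a form of the embedding of \cite{DS}, with explicit leading terms.

\begin{proposition}\label{prop:embed}
The formulas
\begin{equation}\label{eq:gen}
\alpha_e=X_e+X_e^{-1},\qquad \beta_f=\sum_{\text{steps $\mu$ of $f$}}u_\mu,\qquad u_\mu=\prod_{e\in f}\frac{-\mu_e}{2\sin\pi bx_e}\cdot r_\mu
\end{equation}
embed $\cS$ in the algebra of difference operators. The image $F$ of the multicurve $(\lambda,t)$ has $F_\mu=0$ unless $|\mu_e|\le\lambda_e$ for all $e$. For a suitable sign convention for twists,
\begin{equation}\label{eq:lead}
F_\lambda=\frac{C\,e^{\pi ib\,\nu\cdot x}}{\Delta_\lambda}\prod_{\lambda_e>0}X_e^{t_e}\prod_{\lambda_e=0}\alpha_e^{t_e},
\end{equation}
where $C\neq0$ is a constant and $\nu\in\Q^I$ depends only on $\lambda$.
\end{proposition}

\begin{proof}
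Choose the orientation so that the skein module of the handlebody is a right $\cS$-module. It has a basis $\phi_n$ of colorings of $\Gamma$ by Jones--Wenzl projectors, where $n\in\Lambda_+$ satisfies the triangle inequalities at each vertex. We use only colorings far from the boundary of this cone. Put $\{k\}=2\sin\pi b^2k$. The fusion rules \cite{MV} give $\phi_n\alpha_e=-(q^{n_e+1}+q^{-n_e-1})\phi_n$. They express $\phi_n\beta_f$ as a combination of the $\phi_{n+\mu}$, where $\mu$ runs over the steps of $f$. The coefficient has a factor $-1/(\{n_e\}\{n_e+1\})$ for each edge with $\mu_e=-1$. It also has a factor for each vertex of $f$. If the edges at that vertex are $i,j\in f$ and $k$, this factor is
\[
1,\qquad \Big\{\frac{n_j+n_k-n_i}2\Big\},\qquad -\Big\{\frac{n_i+n_j+n_k}2+1\Big\}\Big\{\frac{n_i+n_j-n_k}2\Big\}
\]
for $(\mu_i,\mu_j)=(1,1),(1,-1),(-1,-1)$ respectively.

Linear functionals on the skein module form a left module. Write such a functional as
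\[
\phi_n\mapsto\frac{\psi(x)}{\prod_e\{1\}\{2\}\cdots\{n_e\}},\qquad x_e=(n_e+1)b+b^{-1}.
\]
Then $\alpha_e$ multiplies $\psi$ by $X_e+X_e^{-1}$. The factor of an edge of $f$ becomes $\mu_e/\{n_e+1\}=-\mu_e/(2\sin\pi bx_e)$. Let $\Pi_0$ consist of the weights with at most one minus sign. For $\ell\in\Pi_0$, the number $2\cos\pi b(\ell(x)-b/2)$ equals $\{\ell(n)+1\}$ if $\ell$ has no minus sign, and $-\{\ell(n)\}$ otherwise. Hence the product of the vertex factors is the coefficient in \eqref{eq:r} for $r_\mu$ in the gauge $\Pi_0$, times $-1$ for each vertex with $\mu_i\ne\mu_j$. The number of such vertices is even, so the action is given by \eqref{eq:gen}. The coefficients of a polynomial in these operators are rational in the $e^{\pi ibx_e/2}$. Since $A$ is not a root of unity, they are determined by their values at our colorings. So \eqref{eq:gen} defines a homomorphism.

The bound on $\mu$ is the Clebsch--Gordan rule. To find the coefficient of $\phi_{n+\lambda}$, work modulo diagrams that meet the meridian disc of some edge $e$ in fewer than $n_e+\lambda_e$ points. A crossing of two strands along the same edge can then be removed at the cost of a factor $A^{\pm1}$. With the multicurve in Dehn--Thurston position, the signed number of these crossings is an affine function of $n$. Raising $t_e$ by one changes it by $\pm2n_e$ plus a constant.

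The only other crossings come from arcs that return to the same edge $i$ at a vertex $(i,j,k)$. Put $\ell=\frac12(x_j+x_k-x_i)$. There are $\max(0,-\ell(\lambda))$ such arcs, and they clasp the $m=\ell(n)$ strands that run from $j$ to $k$. A clasp is a full twist of the colors $1$ and $m$. Up to $A\leftrightarrow A^{-1}$ it has eigenvalues $A^{2m}$ and $A^{-2m-4}$, so it equals
\[
A^{2m}\,\mathrm{id}+q^{-1}(q^m-q^{-m})\,U,
\]
where $U$ is the diagram with one cap and one cup. The first term returns to the edge $i$ and drops out. The second is planar and has $m-1$ strands from $j$ to $k$. The returning arcs therefore contribute a constant times $\{m\}\{m-1\}\cdots$, with one factor for each arc. Up to sign, these are the cosines in \eqref{eq:r} for the gauge $\Pi_0$. The normalization of $\psi$ contributes $\pm\Delta_\lambda^{-1}$. This proves \eqref{eq:lead}.

For fixed $\lambda$ the functions \eqref{eq:lead} are linearly independent. Taking $|\lambda|$ maximal in a combination of multicurves shows that the homomorphism is injective.
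\end{proof}

\subsection{The modular double}

A \emph{monomial} is a product of operators $X_e^{\pm1}$ and $u_\mu^{\pm1}$. Its \emph{class} in $H_1(\Sigma;\Z/2)$ is obtained by adding $[\alpha_e]$ for each factor $X_e^{\pm1}$, and $[\beta_f]$ for each factor $u_\mu^{\pm1}$ with $\mu$ a step of $f$. A skein of degree $h$ is a linear combination of monomials of class $h$. In any gauge a monomial has the form $c\,T^{b\lambda}$, where $c(x+b^{-1}l)=\pm c(x)$ for all $l\in\Lambda$.

\begin{lemma}\label{lem:comm}
If $u$ is a monomial of class $h$ and $\wt u$ is a dual monomial of class $\wt h$, then $u\wt u=(-1)^{h\cdot\wt h}\,\wt uu$.
\end{lemma}

\begin{proof}
It suffices to treat generators. We have $X_e\wt u_\mu=(-1)^{\mu_e}\wt u_\mu X_e$ and the dual relation. It remains to show that $u_\mu$ and $\wt u_{\mu'}$ commute, for steps $\mu,\mu'$ of faces $f,f'$. In the coefficient of $u_\mu$, translation by $b^{-1}\mu'$ changes the sign of one sine for each common edge of $f$ and $f'$. It changes the sign of one cosine for each $\ell\in\Pi$ with $\ell(\mu)=-1$ and $\ell(\mu')\ne0$. Comparing with the dual count, we see that the operators commute up to $(-1)^N$, where $N$ is the number of $\ell\in\Pi$ with $\ell(\mu)\ell(\mu')=-1$.

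If $f=f'$, each vertex contributes $0$ or $2$ to $N$. If $f\neq f'$, the common vertices are the ends of the common edges. Each end of a common edge $j$ contributes $1$ if $\mu_j\ne\mu'_j$, and $0$ otherwise. So $N$ is even.
\end{proof}

Fix $H\subset H_1(\Sigma;\Z/2)$. From now on the tilde also replaces $H$ by $H^\perp$. Let $\cU$ be the group of monomials with class in $H$, and let $L\subset\Lambda$ be the lattice of those $\lambda$ for which $\cU$ contains an element $c\,T^{b\lambda}$. It contains $2\Z^I$, as one sees from the quotients $u_\mu u_{\mu'}^{-1}$ for steps of one face. By Lemma \ref{lem:comm}, $\cU$ commutes with $\wt\cU$, and $\cS^H$ commutes with $\wt\cS^{H^\perp}$. For $c\,T^{b\lambda}\in\cU$ and $\wt c\,T^{b^{-1}l}\in\wt\cU$ we put
\begin{equation}\label{eq:eps}
\varepsilon(\lambda,l)=\frac{c(x+b^{-1}l)}{c(x)}=\frac{\wt c(x+b\lambda)}{\wt c(x)}=\pm1 .
\end{equation}
This is a bicharacter of $L\times\wt L$. It depends on the gauge.

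For each edge $e$ we single out a polarization $\Pi_e$. Choose a face $f_0\ni e$. At each end of $e$, let $i$ be the other edge of $f_0$, and take the four weights in which $x_i$ has a plus sign. Choose the weights at the other vertices arbitrarily. Then $s_e\Pi_e=\Pi_e$.

\begin{lemma}\label{lem:gauge}
In the gauge $\Pi_e$, the coefficient of every monomial has period $2b^{-1}$ in $x_e$. In particular $\varepsilon(\lambda,2\delta_e)=\varepsilon(2\delta_e,l)=1$ in this gauge.
\end{lemma}

\begin{proof}
We must show that an even number of the cosines in $u_\mu$ involve $x_e$. Consider an end of $e$, with edges $e,i,k$ and $i\in f_0$. A face that passes through $i$ gives $0$ or $2$ cosines there. A face that passes through $e$ and $k$ gives exactly one. In that case it is the second face along $e$, and it gives one cosine at the other end as well.
\end{proof}

\subsection{Poles and residues}

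A \emph{wall} is a hyperplane $x_e=mb^{-1}+nb$ with $m,n\in\Z$. No cosine in \eqref{eq:r} vanishes identically on a wall, since every weight involves three distinct coordinates. So the order of a pole along a wall does not depend on the gauge.

\begin{definition}\label{def:adm}
A difference operator $F$, with coefficients meromorphic on $\C^I$, is admissible if:
\begin{enumerate}
\item[(a)] it commutes with $W$;
\item[(b)] in every gauge, its coefficients have poles only along walls;
\item[(c)] for each $e$, the coefficients $F^{\Pi_e}_\lambda$ have period $2b^{-1}$ in $x_e$;
\item[(d)] along each wall $x_e=mb^{-1}+nb$ the poles are at most simple, and the residues of $F_\lambda^{\Pi_e}$ and $F_{\lambda'}^{\Pi_e}$ add up to zero, where $\lambda'=\lambda-2(\lambda_e+n)\delta_e$.
\end{enumerate}
\end{definition}

Work in the gauge $\Pi_e$. By (a) and (c), $F$ commutes with the reflection $\sigma:x_e\mapsto2mb^{-1}-x_e$. On the wall in (d) we have $\sigma(x+b\lambda)=x+b\lambda'$. Hence, given (a)--(c), condition (d) is equivalent to the following, for all $e$ and $m$:
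\begin{enumerate}
\item[(d$'$)] if a $\sigma$-invariant meromorphic function has no pole along any of the walls $x_e\in mb^{-1}+b\Z$, then the same is true of its image under $F$.
\end{enumerate}
Indeed, (d) makes the residues cancel in pairs. For the converse, take a generic point $x$ of the wall and apply $F$ to $\sigma$-invariant polynomials with prescribed jets at the points $x+b\lambda$. This shows that $F^{\Pi_e}_\lambda+F^{\Pi_e}_{\lambda'}$ is regular and that $F^{\Pi_e}_\lambda-F^{\Pi_e}_{\lambda'}$ has at most a simple pole.

It follows that the admissible operators form an algebra. \emph{This algebra contains $\cS$.} In fact, the generators \eqref{eq:gen} satisfy (a) and (b) by inspection, and (c) by Lemma \ref{lem:gauge}. Their poles are simple and lie on walls with $n=0$, where (d) follows from commutation with $\sigma$.

We now choose convenient skeins. The hyperplanes $\ell=0$ cut $\R^I_{\ge0}$ into finitely many rational cones. By Gordan's lemma there is a finite set $\Xi\subset\Lambda_+\setminus\{0\}$ such that each $\lambda\in\Lambda_+$ is a sum of elements $\mu_j\in\Xi$ lying in one cone. Fix such a sum for each $\lambda$. It has at most $|\lambda|$ terms. Let $J$ be a subset of the support of $\lambda$. Let $B_{\lambda,J}$ be a product of multicurves $(\mu_j,t_j)$, where the $t_j\in\{0,1\}^I$ are supported in the supports of the $\mu_j$ and add up to the indicator function of $J$. All factors come from a fixed finite set. By Proposition \ref{prop:embed}, $B_{\lambda,J}$ involves only those $r_\mu$ with $|\mu_e|\le\lambda_e$ for all $e$, and
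\begin{equation}\label{eq:B}
(B_{\lambda,J})_\lambda=C\,X^Je^{\pi ib\,\nu\cdot x}/\Delta_\lambda,\qquad X^J=\prod_{e\in J}X_e,
\end{equation}
with $C\ne0$ and with $\nu$ independent of $J$.

\begin{proposition}\label{prop:expand}
Every admissible operator is a finite sum $F=\sum k_{\lambda,J}B_{\lambda,J}$, where the $k_{\lambda,J}$ are entire functions of $(\alpha_e)_{e\in I}$. If $F\in\cS$, they can be taken to be polynomials.
\end{proposition}

\begin{proof}
Use induction on the largest $N=|\lambda|$ with $F_\lambda\ne0$. Let $\lambda\in\Lambda_+$ with $|\lambda|=N$. By (b), the poles of $F_\lambda$ lie on walls. If it has a pole along $x_e=mb^{-1}+nb$, then (d) gives $\lambda'\ne\lambda$ and $F_{\lambda'}\neq0$. So $|\lambda'|\le N$, and hence $-\lambda_e<n\le0$. These walls are zeros of $\Delta_\lambda$. Therefore $k=F_\lambda/(B_{\lambda,\emptyset})_\lambda$ is entire.

By (c), $k$ is a holomorphic function of $(X_e)\in(\C^*)^I$. By (a), it is invariant under $s_e$ when $\lambda_e=0$. In one variable, such a function is $k_0+k_1X$, where
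\begin{equation}\label{eq:split}
k_1(x)=\frac{k(x)-k(-x)}{X-X^{-1}},\qquad k_0=k-k_1X
\end{equation}
are entire functions of $X+X^{-1}$. Doing this for each $e$ in the support of $\lambda$, we get $F_\lambda=\sum_Jk_{\lambda,J}(B_{\lambda,J})_\lambda$. Subtract $\sum_J k_{\lambda,J}B_{\lambda,J}$ for all such $\lambda$. The result is admissible, and by (a) it has no terms with $|\lambda|=N$.

If $F\in\cS$, then $k$ is also rational in fractional powers of the $X_e$. So it is a Laurent polynomial in the $X_e$.
\end{proof}

\section{Bounded representations}

\subsection{A completion of the skein algebra}

Let $\Omega\subset\R^I$ be the set on which no coordinate and no weight vanishes. Consider the tube $\R^I+i\Omega$. For a compact $K\subset\Omega$, let $|\cdot|_K$ be the supremum norm on $\R^I+iK$. All our sines and cosines are bounded above and away from zero there, and the shifts are real. In particular $\cS$ acts faithfully by bounded operators on $L^2(\R^I+iy)$ for each $y\in\Omega$, so bounded representations are abundant.

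Let $\cD$ be the Fr\'echet space of series $F=\sum_{\lambda\in\Lambda}F^\Pi_\lambda T^{b\lambda}$, with coefficients holomorphic on the tube, for which all the seminorms
\[
\|F\|_{K,k}=\sum_\lambda e^{|\lambda|^k}\,|F^\Pi_\lambda|_K,\qquad k=1,2,\dots,
\]
are finite. A change of gauge multiplies $|F_\lambda^\Pi|_K$ by at most $C^{|\lambda|}$, so $\cD$ does not depend on $\Pi$. Multiplication is jointly continuous, because
\begin{equation}\label{eq:subadd}
|y+y'|^k\le C_k+|y|^{k+1}+|y'|^{k+1}.
\end{equation}

\begin{definition}
The algebra $\cA$ is the closure of $\cS^H$ in $\cD$.
\end{definition}

\begin{lemma}\label{lem:inA}
An admissible operator that commutes with $\wt\cU$ belongs to $\cA$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:expand} it is a limit in $\cD$ of elements of $\cS$. Conjugation by a dual monomial is continuous on $\cD$. Choose one element of $\wt\cU$ of each class in $H^\perp$, and average over the conjugations by them. By Lemma \ref{lem:comm}, this projects $\cS$ onto $\cS^H$, and it fixes our operator.
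\end{proof}

\subsection{Automatic continuity}

By a Banach module over a Fr\'echet algebra we mean one whose action is continuous in the operator norm.

\begin{proposition}\label{prop:cont}
Every left or right Banach module over $\cS^H$ extends uniquely to a Banach module over $\cA$.
\end{proposition}

\begin{proof}
We must show that the action is continuous in the topology of $\cD$. Passing to the dual space, we may assume that the module is a left module.

First let $\rho$ be a bounded representation of the whole algebra $\cS$. Choose $y\in\Omega$ such that, for each $e$, the ellipse $2\cos\pi b(\R+iy_e)$ surrounds the spectrum of $\rho(\alpha_e)$. Put $K=Wy$ and fix a gauge. Below, $C\ge1$ is a large constant independent of $F$. Cauchy's formula gives $\|\rho(k)\|\le C|k|_K$ for polynomials $k$ in the $\alpha_e$. Since $B_{\lambda,J}$ is a product of at most $|\lambda|$ factors from a finite set,
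\[
\|\rho(B_{\lambda,J})\|\le C^{|\lambda|},\qquad \sum_\mu|(B_{\lambda,J})^\Pi_\mu|_K\le C^{|\lambda|},\qquad \big|1/(B_{\lambda,J})^\Pi_\lambda\big|_K\le C^{|\lambda|}.
\]
Expand $F\in\cS$ as in Proposition \ref{prop:expand}, and put
\[
a_N=\sum_{|\lambda|=N,\,J}|k_{\lambda,J}|_K,\qquad d_N=\sum_{|\lambda|=N}|F^\Pi_\lambda|_K .
\]
Compare the coefficients of $T^{b\lambda}$ for $\lambda\in\Lambda_+$, and use \eqref{eq:B} and \eqref{eq:split}. After enlarging $C$, we get
\[
a_N\le C^{N+1}\Big(d_N+\sum_{N'>N}C^{N'}a_{N'}\Big).
\]
Multiply by $e^{cN^2}$ and sum over $N$. All the sums are finite. The coefficient of $a_{N'}$ on the right is at most $N'C^{2N'}e^{c(N'-1)^2}$. For large $c$ this is at most $\frac12e^{cN'^2}$ for every $N'\geq1$. Hence
\[
\|\rho(F)\|\le C\sum_NC^Na_N\le C\sum_N e^{cN^2}a_N\le2C\sum_Ne^{cN^2}C^{N+1}d_N\le C'\|F\|_{K,3}.
\]

Now let $M$ be a Banach module over $\cS^H$. We claim that $\cS$ is a finitely generated left $\cS^H$-module. Let $\cS'$ be the part of $\cS$ with degrees in one coset of $H$. Since $\cS$ is Noetherian, the left ideal $\cS\cS'$ is generated by finitely many elements of $\cS'$. Comparing degrees, we see that they generate $\cS'$ over $\cS^H$.

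So $M'=\operatorname{Hom}_{\cS^H}(\cS,M)$ is a closed subspace of some $M^n$, and $\cS$ acts on it by bounded operators. Let $\mathrm{pr}:\cS\to\cS^H$ be the projection. The map that sends $m$ to $(F\mapsto\mathrm{pr}(F)m)$ embeds $M$ in $M'$ as a closed $\cS^H$-submodule. The first case applies to $M'$.
\end{proof}

\section{The Morita bimodule}

\subsection{The two pairings}

Let $\mathcal P$ be the Fr\'echet space of sections, defined and holomorphic on the tube, for which all the seminorms $|e^{|\Re x|^k}\psi_\Pi|_K$ are finite. Let $\mathcal Q$ be the corresponding space of dual sections. Neither depends on $\Pi$, because $S^{\pm1}$ grows at most exponentially. By \eqref{eq:subadd}, the algebras $\cD$ and $\wt\cD$ act continuously on $\mathcal P$ from the left and on $\mathcal Q$ from the right. The actions of $\cA$ and $\wt\cA$ commute.

For $\psi\in\mathcal P$ and $\varphi\in\mathcal Q$ define, in any gauge,
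\begin{align}
\langle\psi,\varphi\rangle&=\sum_{\lambda\in L}\sum_{l\in\wt L}\varepsilon(\lambda,l)\,\psi(x+b^{-1}l)\,\varphi(x+b^{-1}l+b\lambda)\,T^{b\lambda},\label{eq:pair}\\
\langle\psi,\varphi\rangle^\sim&=\sum_{\lambda\in L}\sum_{l\in\wt L}\varepsilon(\lambda,l)\,\psi(x+b\lambda)\,\varphi(x+b\lambda+b^{-1}l)\,T^{b^{-1}l}.\notag
\end{align}
These are continuous bilinear maps to $\cD$ and $\wt\cD$, again by \eqref{eq:subadd}.

The first pairing has a description that uses no gauge. Let $\Theta$ be the operator $\chi\mapsto\psi\cdot\sum_{\lambda\in L}T^{b\lambda}(\varphi\chi)$ on sections. For each $l\in\wt L$ choose $\wt u_l\in\wt\cU$ with shift $b^{-1}l$. Then \eqref{eq:eps} gives $\langle\psi,\varphi\rangle=\sum_l\wt u_l\Theta\wt u_l^{-1}$. It follows that each term of the sum over $\lambda$ commutes with $\wt\cU$. Since $W$ normalizes $\wt\cU$, it also follows that $w\langle\psi,\varphi\rangle w^{-1}=\langle w\psi,w\varphi\rangle$.

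\begin{lemma}\label{lem:assoc}
For $F\in\cA$ and $\wt F\in\wt\cA$ one has
\begin{gather*}
\langle F\psi,\varphi\rangle=F\langle\psi,\varphi\rangle,\qquad
\langle\psi,\varphi F\rangle=\langle\psi,\varphi\rangle F,\qquad
\langle\wt F\psi,\varphi\rangle=\langle\psi,\varphi\wt F\rangle,\\
\langle\psi,\varphi\rangle\psi'=\langle\psi',\varphi\rangle^\sim\psi,\qquad
\varphi'\langle\psi,\varphi\rangle=\varphi\langle\psi,\varphi'\rangle^\sim .
\end{gather*}
\end{lemma}

\begin{proof}
In the first line it suffices, by linearity and continuity, to take $F\in\cU$ and $\wt F\in\wt\cU$. Each identity is then a shift of $\lambda$ or $l$ in \eqref{eq:pair}, combined with \eqref{eq:eps}. In the second line, the two sides of the first identity are the same double sum. The two sides of the last identity differ by the substitution $(\lambda,l)\mapsto(-\lambda,-l)$.
\end{proof}

\subsection{The pairings are limits of skeins}

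By a \emph{strip} we mean a set on which $|\Im x|$ is bounded. We call an entire function \emph{fast} if it is $O(e^{-|\Re x|^k})$ on every strip, for every $k$. Let $P_0\subset\mathcal P$ consist of the sections that are entire and fast in every gauge and satisfy $s_e\psi=-\psi$ for all $e$. Define $Q_0\subset\mathcal Q$ in the same way. The sign in this definition is essential for the next result.

\begin{proposition}\label{prop:key}
If $\psi\in P_0$, $\varphi\in Q_0$ and $\wt F\in\wt\cS^{H^\perp}$, then $\langle\wt F\psi,\varphi\rangle\in\cA$.
\end{proposition}

\begin{proof}
Put $\chi=\wt F\psi$. The operator $\wt F$ satisfies the dual of Definition \ref{def:adm}. So there is an $N_0$ such that, in every gauge, its coefficients become entire after multiplication by
\[
\prod_e\prod_{|m|\le N_0}\sin\pi b^{-1}(x_e-mb^{-1}).
\]
The resulting functions are periodic, and hence bounded on strips. Thus $\chi$ has at most simple poles, along the walls $x_e=mb^{-1}+nb$ with $|m|\le N_0$ and $n$ arbitrary. The summation in \eqref{eq:pair} may make these poles dense, so we first separate the values of $n$.

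The points $mb^{-1}$ are distinct modulo $b$. Let $p_m$ be the trigonometric polynomial of period $b$ and degree $N_0$ that equals $1$ at $mb^{-1}$ and vanishes at the other points $m'b^{-1}$ with $|m'|\le N_0$. Then $\sum_m p_m=1$. Put
\[
\eta(z)=\sum_{|m|\le N_0}p_m(z)\left(\frac{\sin\pi b^{-1}(z-mb^{-1})}{\pi b^{-1}(z-mb^{-1})}\right)^2 .
\]
This function is even, entire, and $O(|z|^{-2})$ on strips. It satisfies $\sum_{n\in\Z}\eta(z-nb)=1$, and it vanishes at $mb^{-1}+nb$ for $|m|\le N_0$ and $n\ne0$. For $\mathbf n\in\Z^I$ put
\[
\chi_{\mathbf n}=\chi\prod_e\eta(x_e-n_eb).
\]
Then $\chi=\sum\chi_{\mathbf n}$, with absolute convergence in $\mathcal P$. Moreover, $\chi_{\mathbf n}$ becomes entire and fast in every gauge after multiplication by $\prod_e\prod_{|m|\le N_0}(x_e-mb^{-1}-n_eb)$.

Let $F^{\mathbf n}_\lambda$ be the coefficient of $T^{b\lambda}$ in $\langle\chi_{\mathbf n},\varphi\rangle$. In every gauge, the series that defines it converges to a meromorphic function on $\C^I$. This function has at most simple poles, and only along the walls $x_e\in b^{-1}\Z+n_eb$. In the gauge $\Pi_e$ it has period $2b^{-1}$ in $x_e$, by Lemma \ref{lem:gauge}.

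We check condition (d) along these walls. Work in the gauge $\Pi_e$, put $n=n_e$, and let $\wt\sigma$ be the reflection $x_e\mapsto2nb-x_e$. Split $\psi=\psi^++\psi^-$ into its even and odd parts under $\wt\sigma$. By the dual of (d$'$), $\wt F\psi^+$ has no poles along the walls $x_e\in b^{-1}\Z+nb$. The function $\wt F\psi^-$ is odd under $\wt\sigma$, and $\eta(x_e-nb)$ is even. Let $R_m$ be the residue of $\chi_{\mathbf n}$ along $x_e=mb^{-1}+nb$, a function of the other variables. We conclude that
\[
R_{-m}=R_m .
\]
Let a circle denote the omission of the coordinate $e$. The residue of $F^{\mathbf n}_\lambda$ along $x_e=mb^{-1}+nb$ is
\[
\sum_{l\in\wt L}\varepsilon(\lambda,l)\,R_{m+l_e}(x^\circ+b^{-1}l^\circ)\;
\varphi\big((m+l_e)b^{-1}+(n+\lambda_e)b,\ x^\circ+b^{-1}l^\circ+b\lambda^\circ\big).
\]
Replace $\lambda_e$ by $-2n-\lambda_e$ and $l_e$ by $-2m-l_e$. The second substitution permutes $\wt L$. The sign $\varepsilon$ is unchanged by Lemma \ref{lem:gauge}, and the factor $R$ is unchanged. The factor $\varphi$ changes sign, because it is odd in $x_e$. So the residues of $F^{\mathbf n}_\lambda$ and $F^{\mathbf n}_{\lambda'}$ add up to zero.

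Let $F^{(N)}$ be the sum of the terms $F^{\mathbf n}_\lambda T^{b\lambda}$ with $|n_e|\le N$ and $|\lambda_e+n_e|\le N$ for all $e$. For each $\mathbf n$, the range of $\lambda$ is stable under the substitutions $\lambda_e\mapsto-2n_e-\lambda_e$. So $F^{(N)}$ satisfies (b), (c) and (d). It satisfies (a) because $s_e\chi_{\mathbf n}=-\chi_{s_e\mathbf n}$ and $s_e\varphi=-\varphi$. It commutes with $\wt\cU$, and hence lies in $\cA$ by Lemma \ref{lem:inA}. Finally, $F^{(N)}\to\langle\chi,\varphi\rangle$ in $\cD$ by absolute convergence.
\end{proof}

\subsection{Decomposition of the identity}

\begin{proposition}\label{prop:one}
There are families $\psi_s\in P_0$ and $\varphi_s\in Q_0$, indexed by a compact cube and continuous in $\mathcal P$ and $\mathcal Q$, such that $\int\langle\psi_s,\varphi_s\rangle\,ds=1$.
\end{proposition}

\begin{proof}
By \eqref{eq:dilog}, the formulas
\[
\mathbf E_\Pi=\prod_{\ell\in\Pi}E(\ell(x)),\qquad \mathbf E^*_\Pi=\prod_{\ell\in\Pi}E(-\ell(x))
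\]
define a section and a dual section. Both are $W$-invariant, and both are entire of finite order in every gauge. The function
\[
\omega(x)=\prod_ex_e\exp\big(-\cosh\sqrt{x_e}-\cos\sqrt{x_e}\big)
\]
is entire and odd in each variable. It is fast, since on a strip the real part of $\cosh\sqrt z+\cos\sqrt z$ is asymptotic to $\frac12e^{\sqrt{|z|}}$.

Let $\mathcal E$ be the Fr\'echet space of $W$-invariant entire functions that are bounded on strips. Put $\theta=2\pi/b$. For $p\in\mathcal E$ and $s\in[0,\theta]^I$ set
\[
\psi_s=p\,\omega\,\mathbf E\prod_e\frac{\sin s_ex_e}{x_e},\qquad
\varphi_s=\omega\,\mathbf E^*\prod_e\cos(\theta-s_e)x_e .
\]
These belong to $P_0$ and $Q_0$. In one variable,
\[
\int_0^\theta\frac{\sin sz}{z}\,\cos(\theta-s)z'\,ds=\frac{\cos\theta z'-\cos\theta z}{z^2-z'^2}.
\]
This entire function vanishes identically on the lines $z'=z+nb$ with $n\in\Z\setminus\{0\}$. On $z'=z$ it equals $\theta\sin(\theta z)/2z$. Hence only $\lambda=0$ survives in $\int\langle\psi_s,\varphi_s\rangle\,ds$, and the integral is the operator of multiplication by
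\[
\Phi_p(x)=\sum_{l\in\wt L}(p\Phi)(x+b^{-1}l),\qquad
\Phi=\omega^2\prod_{\text{all }\ell}E(\ell(x))\prod_e\frac{\theta\sin\theta x_e}{2x_e}.
\]
It remains to find $p$ with $\Phi_p=1$.

We first show that for every $x\in\C^I$ there is an $l\in\wt L$ with $\Phi(x+b^{-1}l)\ne0$. The zeros of $\Phi$ are the points where some $x_e$ lies in $\frac b2\Z$ or some $\ell(x)$ is of the form \eqref{eq:zeros}. Choose a $\Q$-linear map $\xi:\C\to\Q$ with $\xi(b)=1$ and $\xi(b^{-1})=0$. Put $y=(\xi(x_e))\in\Q^I$. Choose $l\in2\Z^I$ with nonzero coordinates, such that $\ell(l)<0$ for every weight with $\ell(y)>0$. A multiple of a small rational perturbation of $-y$ will do. Now consider $x+Nb^{-1}l$ for large integers $N$. None of its coordinates lies in $\frac b2\Z$. If a weight $\ell$ takes a value \eqref{eq:zeros} there, then applying $\xi$ gives $\ell(y)=n>0$. But then $\ell(l)<0$, and the value has negative real part. This is a contradiction.

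Next, let $\Phi(x^0)\ne0$, and put
\[
p(x)=\prod_e\frac{\cos2\pi bx_e-\cos2\pi bx_e^0}{(x_e^2-(x^0_e)^2)^{k_e}},
\]
where $k_e\in\{1,2\}$ is the order of the zero of the numerator at $x_e^0\neq0$. Then $p\in\mathcal E$. On $x^0+b^{-1}\wt L$ it is nonzero exactly at the points of $Wx^0$. At those points $p\Phi$ takes one and the same value, so $\Phi_p(x^0)\ne0$.

Thus the $\Phi_p$ are $W$-invariant holomorphic functions without a common zero on the Stein manifold $\C^I/b^{-1}\wt L\cong(\C^*)^{3g-3}$. For any point, those $p$ for which $\Phi_p$ vanishes there form a proper closed subspace of $\mathcal E$. By Baire's theorem we can choose $p_0,\dots,p_{3g-3}$ in turn, so that $\Phi_{p_j}$ does not vanish identically on any component of the common zero set of its predecessors. These functions have no common zero. By Cartan's Theorem B, there are holomorphic functions $k_j$ on the quotient with $\sum k_j\Phi_{p_j}=1$. After averaging over $W$ they lie in $\mathcal E$. Then $p=\sum k_jp_j$ satisfies $\Phi_p=1$.
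\end{proof}

\subsection{The equivalence}

The following is the Banach version of a standard fact of Morita theory.

\begin{lemma}\label{lem:morita}
Let $\cL$ be a unital Fr\'echet algebra with an idempotent $\mathbf e$. Suppose that $1=\int v_zu_z\,dz$, for continuous families $u_z\in\mathbf e\cL$ and $v_z\in\cL\mathbf e$ on a compact space with a finite measure. Then $V\mapsto\mathbf eV$ is an equivalence from Banach $\cL$-modules to Banach $\mathbf e\cL\mathbf e$-modules. The space $V$ is isomorphic to a complemented subspace of some $(\mathbf eV)^n$. The norm closure of $\cL$ in $\End V$ is Morita equivalent to that of $\mathbf e\cL\mathbf e$ in $\End\mathbf eV$.
\end{lemma}

\begin{proof}
Let $\phi:\mathbf eV\to\mathbf eV'$ be a morphism. Any extension of it to $V$ must be given by $\widehat\phi(m)=\int v_z\phi(u_zm)\,dz$. This formula does extend $\phi$. It is $\cL$-linear, because
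\[
\widehat\phi(am)=\iint v_z\,\phi(u_zav_{z'}u_{z'}m)=\iint v_zu_zav_{z'}\,\phi(u_{z'}m)=a\widehat\phi(m).
\]
So the functor is fully faithful.

Given a Banach $\mathbf e\cL\mathbf e$-module $M$, let $V$ be the space of continuous $\mathbf e\cL\mathbf e$-linear maps $\xi:\mathbf e\cL\to M$, with the action $(a\xi)(u)=\xi(ua)$. Put $\|\xi\|=\sup_z\|\xi(u_z)\|$. From $\xi(u)=\int(uv_z)\,\xi(u_z)\,dz$ we get
\[
\|\xi(u)\|\le\|\xi\|\int\|uv_z\|_{\End M}\,dz .
\]
The last integral is a continuous seminorm in $u$. Hence $V$ is complete and the action is continuous in the operator norm. The map $\xi\mapsto\xi(\mathbf e)$ identifies $\mathbf eV$ with $M$.

Finally, let $\mathcal C$ be the norm closure of $\cL$ in $\End V$. A fine Riemann sum $\sum_{j=1}^nc_jv_{z_j}u_{z_j}$ is invertible in $\mathcal C$. It factors through $(\mathbf eV)^n$, which gives the second assertion. It also shows that $\mathcal C\mathbf e\,\mathcal C=\mathcal C$. So $\mathcal C$ is Morita equivalent to $\mathbf e\,\mathcal C\mathbf e$, which is the closure of $\mathbf e\cL\mathbf e$.
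\end{proof}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, let $\tau$ be real and irrational, and let $H$ be a subgroup of $H_1(\Sigma;\Z/2)$. There is a $\C$-linear equivalence
\[
\Ban(\cS^H_\tau)\longrightarrow\Ban\big(\cS^{H^\perp}_{-1/\tau}\big),\qquad M\mapsto\wt M,
\]
with the following properties.
\begin{enumerate}
\item Each of the Banach spaces $M$, $\wt M$ is isomorphic to a complemented subspace of a finite power of the other. In particular, $M$ is isomorphic to a Hilbert space if and only if $\wt M$ is.
\item The norm closures of $\cS^H_\tau$ in $\End M$ and of $\cS^{H^\perp}_{-1/\tau}$ in $\End\wt M$ are Morita equivalent rings.
\end{enumerate}
\end{theorem}

\begin{proof}
The statement is symmetric in $(\tau,H)$ and $(-1/\tau,H^\perp)$, so we may assume that $\tau=b^2>0$. Let $P\subset\mathcal P$ be the closed span of $\cS^H\wt\cS^{H^\perp}P_0$, and let $Q\subset\mathcal Q$ be the closed span of $Q_0\cS^H\wt\cS^{H^\perp}$. Both are stable under $\cA$ and $\wt\cA$. By Lemma \ref{lem:assoc},
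\[
\langle F\wt F\psi,\ \varphi F'\wt F'\rangle=F\,\langle\wt F'\wt F\psi,\varphi\rangle\,F' .
\]
So Proposition \ref{prop:key} and continuity give $\langle P,Q\rangle\subset\cA$. Dually, $\langle P,Q\rangle^\sim\subset\wt\cA$. Form the space
\[
\cL=\begin{pmatrix}\cA&P\\ Q&\wt\cA^{\mathrm{op}}\end{pmatrix},\qquad
\psi\cdot\varphi=\langle\psi,\varphi\rangle,\qquad\varphi\cdot\psi=\langle\psi,\varphi\rangle^\sim .
\]
Lemma \ref{lem:assoc} and its dual say that the matrix product is associative. So $\cL$ is a Fr\'echet algebra.

Let $\mathbf e_1,\mathbf e_2$ be its diagonal idempotents. Proposition \ref{prop:one} gives $1=\mathbf e_2\mathbf e_2+\int\psi_s\cdot\varphi_s\,ds$, so Lemma \ref{lem:morita} applies to $\mathbf e_2$. By the dual of Proposition \ref{prop:one} it also applies to $\mathbf e_1$. Thus the Banach modules over $\cA$ and over $\wt\cA^{\mathrm{op}}$ form equivalent categories, with properties (1) and (2). By Proposition \ref{prop:cont}, these are the categories of Banach modules over $\cS^H_\tau$ and over the opposite algebra of $\cS^{H^\perp}_{1/\tau}$. Reversing the interval in $\Sigma\times[0,1]$ identifies the latter algebra with $\cS^{H^\perp}_{-1/\tau}$.
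\end{proof}

\section{Action of the modular group}

\subsection{The transformation $\tau\mapsto\tau+1$}

This transformation replaces $A$ by $iA$. The proof of the next statement adapts March\'e's comparison \cite{Ma} of the skein algebras at $A=-1$ and $A=-i$.

\begin{proposition}\label{prop:T}
If $H\subset H^\perp$, then $\cS^H_\tau\cong\cS^H_{\tau+1}$.
\end{proposition}

\begin{proof}
Choose a symplectic basis of $H_1(\Sigma;\Z)$ such that every integral class that reduces into $H$ has coordinates $\xi=(m,2n)$ with $m,n\in\Z^g$. For classes of this form put $\kappa(\xi)=(-1)^{m\cdot n}$. Their intersection numbers are even, and
\[
\kappa(\xi+\xi')=i^{\,\xi\cdot\xi'}\kappa(\xi)\kappa(\xi'),\qquad
\kappa(\xi-2\zeta)=(-1)^{\xi\cdot\zeta}\kappa(\xi)\quad(\zeta\in H_1(\Sigma;\Z)).
\]
Let $D$ be an oriented link diagram with class in $H$, with $n(D)$ components and writhe $w(D)$. Put
\[
\vartheta(D)=(-1)^{n(D)}\,i^{w(D)}\,\kappa([D]).
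\]
Reversing a component $D_0$ multiplies each of the last two factors by $(-1)^{[D]\cdot[D_0]}$. So $\vartheta$ is an invariant of unoriented framed links. It is multiplicative under stacking, and a trivial circle changes its sign.

Let $D_+$ and $D_-$ be the smoothings of a crossing that have the coefficients $A$ and $A^{-1}$. We claim that $\vartheta(D_\pm)=\pm i\,\vartheta(D)$. The oriented smoothing of a crossing of sign $\pm$ is $D_\pm$. It changes $n$ by one and $w$ by $\mp1$, so it satisfies the claim. If two different components cross, we can give the crossing either sign, and we are done. For a self-crossing, the two arcs of the oriented smoothing lie on different components. Reverse one of them. The other smoothing is then obtained by an oriented saddle, which changes $n$ by one and preserves $w$ and the homology class. Hence $\vartheta(D_-)=-\vartheta(D_+)$, and the claim follows.

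Therefore $D\mapsto\vartheta(D)D$ carries the Kauffman relations at $A$ to those at $iA$, and it is an isomorphism of algebras.
\end{proof}

\begin{theorem}\label{thm:modular}
If $H=H^\perp$, then for every real irrational $\tau$ and every $\gamma\in PSL_2(\Z)$ there is an equivalence $\Ban(\cS^H_\tau)\simeq\Ban(\cS^H_{\gamma\tau})$ with the two properties listed in Theorem \ref{thm:main}.
\end{theorem}

\begin{proof}
The transformations $\tau\mapsto-1/\tau$ and $\tau\mapsto\tau+1$ generate $PSL_2(\Z)$. Apply Theorem \ref{thm:main} and Proposition \ref{prop:T}. Both properties are preserved under composition.
\end{proof}

\subsection{Further questions}

The categories in \eqref{eq:S} and \eqref{eq:mod} depend only on the surface, on $H$ and on $\tau$, but our bimodule is built from one pants decomposition. We have not proved that the equivalence is independent of this choice, or that it commutes with the mapping class group. A natural candidate for the required intertwiner is the fusion kernel of Liouville theory, integrated along contours parallel to the direction of the shifts. It is also open whether, as for quantum tori \cite{R1}, the Morita class determines the $GL_2(\Z)$-orbit of $\tau$. Finally, an extension of the construction to polygons would bring it into contact with the universal Teichm\"uller space, and with the infinite tensor product proposed in \cite{FK}.

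\end{document}
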